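# Uniformization of compact Kähler manifolds with holomorphic Cartan geometries

Claude

*Autonomous unpublished manuscript*

**Abstract.** Up to a finite cover, a compact Kähler manifold with a holomorphic Cartan geometry is a bundle of flag manifolds over a smooth family of tori over a canonically polarized base. We prove that the base is locally Hermitian symmetric for every flat geometry and for every parabolic geometry, flat or not. We also classify, up to finite covers, the compact Kähler manifolds without rational curves that carry a holomorphic $(G,X)$-structure. As consequences we obtain the Kähler case of the Dumitrescu–McKay conjecture and the classification of holomorphic conformal structures on compact Kähler manifolds.

## 1. Introduction

A holomorphic Cartan geometry on $M$ modelled on $G/H$ is a holomorphic principal $H$-bundle $E\to M$ with an equivariant holomorphic parallelism $\omega:TE\to\mathfrak g$ that reproduces the generators of the $H$-action. It is *flat* if its curvature $\kappa=d\omega+\frac12[\omega,\omega]$ vanishes. Flat geometries are the $(G,X)$-structures, with $X=G/H$. It is *parabolic* if $G$ is semisimple and $G/H$ is a flag manifold.

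McKay [M1] proved that parabolic geometries extend across analytic sets of codimension two. The global question in this subject, going back to Gunning and to Kobayashi and Ochiai, is which compact manifolds carry such geometries. In dimension one the answer comes from the uniformization theorem.

Throughout, manifolds are connected and may be points. A *finite cover* means a finite étale cover.

**Theorem A.** Let $M$ be a compact Kähler manifold with a holomorphic Cartan geometry, with arbitrary model. After a finite cover there are holomorphic submersions
$$M\longrightarrow M'\xrightarrow{\ f\ }B$$
such that the first is a fibre bundle with fibre a flag manifold $Y$, the fibres of $f$ are complex tori, and $K_B$ is ample.

**Theorem B.** Suppose in addition that one of the following holds:

- (a) the geometry is flat;
- (b) the Lie algebra of $G$ is reductive, as for every parabolic geometry;
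- (c) the fibres of $f$ are points, as when $M$ is of general type.

Then $B$ is a quotient of a bounded symmetric domain $D$, and the universal cover of $M$ is biholomorphic to $Y\times\mathbb C^k\times D$.

By a *Kuga family* we mean a compact Kähler manifold that is a smooth family of tori over a quotient $\Gamma\backslash D$, with totally geodesic period map from $D$ to Siegel space. The fibres are polarized by the Kähler class. The period map may be constant, and no section is assumed.

**Theorem C.** If the geometry is flat, then $M'\to B$ is a Kuga family. Conversely, every Kuga family carries a flat holomorphic Cartan geometry.

**Corollary D.** A compact Kähler manifold with finite fundamental group and a holomorphic Cartan geometry is a flag manifold with its model geometry.

**Corollary E.** A compact Kähler manifold of dimension at least $3$ with a holomorphic conformal structure is a quadric, a finite étale quotient of a torus, or a quotient of the Lie ball. The conformal structure is flat.

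By [M1], in the parabolic and conformal cases the structure need only be given off an analytic set of codimension two.

### Previous results

- Kobayashi and Ochiai [KO1, KO2] treated projective and conformal structures on surfaces and on Kähler–Einstein manifolds.
- Jahnke and Radloff classified projective manifolds with flat projective structures [JR1] and with flat conformal structures [JR2]. The curved conformal case was known for projective threefolds and is left open in [JR2].
- For arbitrary models, Biswas and McKay settled the case $c_1=0$ ([BM1], see also [Du]) and constructed the bundle $M\to M'$ [BM2]. For flat geometries with algebraic model on projective manifolds, they obtained abelian fibrations over a canonically polarized base, without identifying the base [BM3].
- McKay [M2] classified parabolic geometries on manifolds of general type. Assuming abundance, he reduced the other projective cases to abelian schemes.
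- Corollary D was conjectured for all compact complex manifolds in [DM]; see [BDM] for partial results.

The main novelty is the identification of $B$ and of the family over it. A proof of abundance has recently been announced [OA]. We do not use it.

We do not prove local symmetry of $B$ for curved geometries with non-reductive $\mathfrak g$ when the fibres of $f$ have positive dimension. We prove the Kuga property only for flat geometries.

### First reduction

By [BM2, Theorem 2], $M$ is a holomorphic bundle of flag manifolds over a compact Kähler manifold $M'$ without rational curves, and $(E,\omega)$ is also a Cartan geometry on $M'$, with the same $G$. If $M'$ is a point, the geometry is the model.

So **we assume in §§2–7 that $M$ contains no rational curve**, and put $n=\dim M$. Then $K_M$ is nef. This is Mori's theorem if $M$ is projective, and follows from Cao–Höring [CH] and Ou [Ou] in general. We use the preprint [Ou] only here.

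## 2. Preliminaries

We allow a model to be a pair $(\mathfrak g,H)$, where $H$ acts on the Lie algebra $\mathfrak g\supset\mathfrak h$ by automorphisms that extend its adjoint action and have derivative $\operatorname{ad}$. For an $H$-module $U$, write $\mathcal U=E\times_HU$. The bundle $\mathcal A=E\times_H\mathfrak g$ has a surjection $\pi:\mathcal A\to T_M$.

If $W$ is a $(\mathfrak g,H)$-module, then $\nabla=d+\omega$ is a holomorphic connection on $\mathcal W$, so $c_1(\mathcal W)=0$. If $U\subset W$ is an $H$-submodule and $s$ is a local section of $\mathcal U$, then
$$\nabla_{\pi(a)}s\equiv a\cdot s\pmod{\mathcal U}\qquad(a\in\mathcal A).\tag{1}$$

A *Killing field* is a local $H$-invariant vector field on $E$ preserving $\omega$. Equivalently, it is a section $a$ of $\mathcal A$ with $\nabla a+\kappa(\pi a,\cdot)=0$. This equation says that $a$ is parallel for a holomorphic connection. Germs of Killing fields therefore continue along all paths and form a local system $\mathfrak k$ on $M$.

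### Making the structure group algebraic

Divide the given Lie algebra by its largest ideal contained in the isotropy algebra, obtaining a pair $(\mathfrak g_0,\mathfrak h_0)$. Let $\mathcal A_0$ be the bundle associated with $\mathfrak g_0$. Redefine
$$H=\operatorname{Aut}(\mathfrak g_0,\mathfrak h_0),\qquad \mathfrak g=(\mathfrak g_0\rtimes\mathfrak h)/\{(x,-\operatorname{ad}x):x\in\mathfrak h_0\}.$$
Then $H$ is linear algebraic, $\mathfrak g_0$ is an ideal of $\mathfrak g$, and $\mathfrak g/\mathfrak h=\mathfrak g_0/\mathfrak h_0$.

Extension of structure group gives a geometry $(E,\omega)$ of type $(\mathfrak g,H)$, which is flat if the original one is. Here $E$ is the bundle of Lie algebra isomorphisms $(\mathfrak g_0,\mathfrak h_0)\to(\mathcal A_0,\ker\pi)$. The form $\omega$ is determined by its images in $\operatorname{Der}\mathfrak g_0$ and $\mathfrak g/\mathfrak h$, that is, by $\nabla$ and $\pi$. So automorphisms of $(\mathcal A_0,[\,,],\nabla,\pi)$ lift to $(E,\omega)$. After a finite cover we replace $H$ by its identity component.

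Call $\mathcal U$ *natural* if $U$ is an algebraic $H$-module. Define the iterated jet bundles $\mathcal J_0=T_M$ and $\mathcal J_{r+1}=J^1\mathcal J_r$. They are iterated extensions of tensor bundles.

**Lemma 1.**

1. For large $r$, the bundle $\mathcal A_0$ embeds as a subbundle of $\mathcal J_r$. Its images in $\mathcal J_r$ and $\mathcal J_{r+1}$ determine $\pi$ and $\nabla$.
2. Every natural bundle is a subbundle of a direct sum of bundles $\mathcal A_0^{\otimes p}\otimes\mathcal A_0^{*\otimes q}\otimes K_M^{m}$, with $m\in\mathbb Z$.

*Proof.* Put $j_0=\pi$. Let $j_{r+1}$ be the splitting $\mathcal A_0\to J^1\mathcal A_0$ given by $\nabla$, followed by $J^1j_r$. By (1), $\ker j_r$ is associated with $\mathfrak h_r$, where
$$\mathfrak h_{r+1}=\{x\in\mathfrak h_r:[\mathfrak g_0,x]\subset\mathfrak h_r\}.$$
This sequence stabilizes at an ideal contained in $\mathfrak h_0$, hence at zero. The image of $j_{r+1}$ is the graph of the splitting. This proves the first assertion.

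Up to finite index, $H$ is the stabilizer in $GL(\mathfrak g_0)\times\mathbb C^*$ of a vector, namely the pair consisting of the bracket and a generator of $\bigwedge^n\mathfrak h_0^\perp$. Here $\mathbb C^*$ rescales the generator. The quotient by $H$ is thus quasi-affine. By [BHM], every algebraic $H$-module embeds in a module of $GL(\mathfrak g_0)\times\mathbb C^*$, which gives the second assertion. ∎

Since $\mathfrak h$ contains no nonzero ideal of $\mathfrak g$, the first argument also applies to $\mathcal A$. It shows that a Killing field is determined by its projection to $M$.

**Lemma 2.** Let $X$ be a compact Kähler manifold of dimension $d$ with $K_X$ nef, and let $\mathcal W$ be a bundle with a holomorphic connection. For every Kähler class $\alpha$,
$$\mu_{\max,\alpha}(\mathcal W)\le \operatorname{rk}(\mathcal W)\,K_X\cdot\alpha^{d-1}.$$

*Proof.* Generic semipositivity [En, Ca] gives $\mu_{\min}(\Omega_X)\ge0$, so $\mu_{\max}(\Omega_X)\le K_X\cdot\alpha^{d-1}$. A proper nonzero Harder–Narasimhan subsheaf $\mathcal W_i$ has positive degree, so it is not preserved by the connection. The resulting nonzero map $\mathcal W_i\to\Omega_X\otimes\mathcal W/\mathcal W_i$ shows that consecutive slopes differ by at most $\mu_{\max}(\Omega_X)$. The smallest slope is at most $0$. ∎

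## 3. Finding the tori

A *natural system* is a finite-dimensional space of sections of a natural bundle that spans a subsheaf of rank one. It defines a meromorphic map to a projective space. Tensor products of natural systems are natural systems.

The next argument combines curvature invariants, as used by Gromov [Gr] and Dumitrescu [Du], with Zuo's theorem on linear representations, as used for flat structures in [JR1, BM3].

**Proposition 3.** After a finite cover there is a natural system whose map $\phi$ is holomorphic near its general fibres, and the components of these fibres are finite étale quotients of tori.

*Proof.* After a finite cover, the monodromy of $\mathfrak k$ has connected Zariski closure, and its image modulo the radical of that closure is torsion-free. Choose a natural system whose map $\phi$ has maximal rank. Taking tensor products shows that the map of any other natural system is constant on the components of general fibres of $\phi$. We apply this to two maps.

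*Curvature invariants.* Let $\Phi$ be the equivariant map from $E$ to an algebraic $H$-module given by the curvature function and its derivatives up to a large order. By Cartan's theorem on parallelisms [St, Ch. VII, §4], Killing fields span $\ker d\Phi$ on a dense open set.

By Rosenlicht's theorem, finitely many rational invariants $\psi_i$ separate the general orbits in the Zariski closure $\Sigma$ of $\Phi(E)$. They define a meromorphic map $\psi$ on $M$. Killing fields preserve $\psi$ and generically span $\ker d\psi$.

Each $\psi_i$ comes from a natural system. Indeed, for large $d$,
$$U=\{q\in\mathbb C[\Sigma]_{\le d}:\psi_iq\in\mathbb C[\Sigma]_{\le d}\}$$
is a nonzero $H$-module. Evaluating $q$ and $\psi_iq$ along $\Phi$ gives two sections of $\mathcal U^*$ with ratio $\psi_i\circ\Phi$.

*Monodromy.* Apply the Kähler version of Zuo's theorem [CCE, Théorème 1] to the semisimple quotient of the monodromy of $\mathfrak k$. It gives a morphism $M\to S$ onto a variety of general type, on whose fibres that representation is trivial. Pluricanonical forms of $S$ pull back to natural systems.

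Let $M_1\to M$ be the functorial resolution of the graph of $\psi$. Killing fields lift to $M_1$, since their flows preserve the graph. Resolve $\phi$ by a further Kähler modification, and let $F$ be a component of a general fibre. We may assume $\dim F>0$. By maximality, $F$ maps into a general fibre $X\subset M_1$ of $\psi$, and to a point of $S$. Hence the monodromy of $\mathfrak k|_F$ is triangular, and $\mathfrak k\otimes\mathcal O_F$ is an iterated extension of flat line bundles.

Evaluation $\mathfrak k\otimes\mathcal O_F\to T_X|_F$ is generically surjective. Its top exterior power gives a nonzero map from a flat line bundle to $K_X^{-1}|_F$, with zero divisor $Z$. Write $K_{M_1}=K_M+R$, where $R$ is effective and its support is the exceptional locus. Since $X$ has trivial normal bundle,
$$K_M|_F+R|_F+Z\equiv0.$$
As $K_M$ is nef, $R|_F=Z=0$. Thus the image of $F$ in $M_1$ avoids the exceptional locus, and evaluation is surjective everywhere on $F$.

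Recall from [DPS] that a nef bundle with $c_1=0$ is *numerically flat*. Such bundles have vanishing Chern classes, they are closed under duals, extensions and tensor products, and their nonzero sections have no zeros. We have shown that $T_X|_F$ is numerically flat. Hence so are $T_M|_F$, $\mathcal J_r|_F$, and the quotient $\mathcal A_0^*|_F$ of $\mathcal J_r^*|_F$.

By Lemma 1, the sections defining $\phi$ have no common zero on the image of $F$ in $M$. So $\phi$ is holomorphic near that image, which is smooth with trivial normal bundle. Its Chern classes vanish, so it is a torus quotient by Yau's theorem. ∎

## 4. Proof of Theorem A

Proposition 3 and Stein factorization give a dense Zariski open set $M^\circ$ and a proper submersion $M^\circ\to Z^\circ$ whose fibres are torus quotients, of dimension $k$ say.

**Step 1. Translations are Killing fields.** Over a small ball in $Z^\circ$, a finite cover of the family is a family of tori with period lattice $\Lambda$, the translation lattice of the fibre. The compact group $\mathbb T=\Lambda_{\mathbb R}/\Lambda$ acts on it by biholomorphisms.

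On each fibre, $\mathcal J_r$ has a $\mathbb T$-invariant filtration with equivariantly trivial quotients. All holomorphic sections of such a bundle are invariant, because $\mathbb T$ is compact. Every subbundle with $c_1=0$ is invariant too. Indeed, its determinant maps nontrivially to a trivial graded piece of an exterior power, so it is trivial and is spanned by a section.

Apply this to the images of $\mathcal A_0$ in Lemma 1 and to the graph of the bracket. We find that $\mathbb T$ acts on $(E,\omega)$. Thus $\Lambda$ is a local system of commuting Killing fields on $M^\circ$. Since $\pi_1(M^\circ)\to\pi_1(M)$ is onto, it extends to a subsystem $\Lambda\subset\mathfrak k$ on $M$. Put $V=\Lambda\otimes\mathbb C$.

After a finite cover, the monodromy group $\Gamma\subset GL(\Lambda)$ is trivial modulo $3$, hence torsion-free. The general fibres are then tori with lattice $\Lambda$. Let $\hat M\to M$ be the covering with group $\Gamma$.

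**Step 2. The translations act locally freely.** A Kähler form $\eta$ on $M$ induces a $\Gamma$-invariant symplectic form $\sigma$ on $\Lambda_{\mathbb R}$. The period map $p(x)=\ker(V\to T_x\hat M)$ is defined over $M^\circ$, with values in the Siegel space of $\sigma$. That space is a bounded domain, so $p$ extends to $\hat M$.

By compactness of $M$, the length of the vector field $v\in\Lambda_{\mathbb R}$ at $x$ is at most a constant times the Hodge norm of $v$ at $p(x)$. Since $p$ is constant along trajectories, these fields are complete. So $\mathbb T$ acts on $\hat M$.

Average $\eta$ over $\mathbb T$; it still descends to $M$. For $v,w\in\Lambda_{\mathbb R}$, the function $\eta(v,w)$ is now constant, because the two fields commute and preserve $\eta$. It equals $\sigma(v,w)$. As $\sigma$ is nondegenerate, the action is locally free. By continuity all orbits are complex, and they form a regular holomorphic foliation.

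**Step 3. After a finite cover the action is free.** The formula $\sigma(\vartheta(\cdot),w)=\eta(\cdot,w)$ defines a closed $1$-form $\vartheta$ on $M$ with values in $\Lambda_{\mathbb R}$, and $\vartheta(v)=v$. For a general fibre $F$, the identity therefore lies in the image of
$$H^1(M,\Lambda_{\mathbb R})\to H^1(F,\Lambda_{\mathbb R})=\operatorname{End}\Lambda_{\mathbb R}.$$
The same then holds over $\mathbb Q$. So there is a cocycle $c:\pi_1(M)\to\Lambda_{\mathbb Q}$ that is the identity on $\pi_1(F)=\Lambda$. Its denominators are bounded. Passing to the finite-index subgroup $c^{-1}(\Lambda)$, we may assume that $c$ takes values in $\Lambda$.

Suppose that translation by $t\in\Lambda_{\mathbb R}$ sends $x\in\hat M$ to $\gamma x$, with $\gamma\in\Gamma$. Then $\gamma$ fixes $p(x)$, so it has finite order and is trivial. By local freeness, $mt\in\Lambda$ for some $m>0$. The trajectory of $t$ through $x$ is a loop in $\hat M$ whose $m$-th power is homotopic to $mt\in\pi_1(F)$. Applying $c$ gives $t\in\Lambda$.

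Thus $\mathbb T\rtimes\Gamma$ acts freely and properly on $\hat M$. The quotient is a compact complex manifold $B$, and $f:M\to B$ is a smooth family of tori.

The distribution $\ker\vartheta$ is integrable and translation invariant. It is complex, being the $\eta$-orthogonal complement of the fibres. Its leaves cover $B$. Hence:

(∗) *The leaves of $\ker\vartheta$ give local holomorphic sections of $f$, any two of which differ by a locally constant element of $\mathbb T$.*

**Step 4. $K_B$ is ample.** Let $b=\dim B$, and assume $b>0$. The form $f_*\eta^{k+1}$ is Kähler, and $\phi$ descends to a generically finite map on $B$. So $B$ is projective. A rational curve in $B$ would lift to a leaf in $M$. Thus $B$ has no rational curves, and $K_B$ is nef.

Put $\mathcal V=V\otimes\mathcal O_B$, and let $\mathbb E\subset\mathcal V$ be the Hodge bundle, with fibres $p(x)$. The vertical tangent bundle is the pullback of $\mathcal V/\mathbb E\cong\mathbb E^*$, so $K_M=f^*(K_B+\det\mathbb E)$.

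Let $L$ be the line bundle of our natural system, and let $L_0$ be ample on $B$. Some $mL-f^*L_0$ is effective. By Lemmas 1 and 2,
$$f^*L_0\cdot\alpha^{n-1}\le C\,K_M\cdot\alpha^{n-1}$$
for all Kähler classes $\alpha$, with $C$ independent of $\alpha$. Take $\alpha=f^*\beta+\varepsilon[\eta]$ and let $\varepsilon\to0$. Then apply Lemma 2 to $\mathbb E\subset\mathcal V$. For all Kähler classes $\beta$ on $B$ we obtain
$$L_0\cdot\beta^{b-1}\le C\,(K_B+\det\mathbb E)\cdot\beta^{b-1}\le C'K_B\cdot\beta^{b-1}.$$

Put $\beta=K_B+tL_0$ and let $t\to0$. If $K_B$ had numerical dimension $\nu<b$, the left side would have exact order $t^{b-1-\nu}$ and the right side would be $O(t^{b-\nu})$. So $K_B$ is big. It is ample because $B$ has no rational curves [Ka]. ∎

## 5. A criterion for local symmetry

By (∗), $M$ is obtained from the family $\mathbb E^*/\Lambda\to B$ by regluing with locally constant translations. These act on $(E,\omega)$, so $\mathbb E^*/\Lambda$ carries a locally isomorphic geometry. To study $B$ and the period map **we may therefore assume that $f$ has a section**.

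In §§5–6 we assume $b>0$ and restrict all bundles to this section. Then $T_M=T_B\oplus\mathbb E^*$. The translation fields give a map $\mathcal V\to\mathcal A$ whose composite with $\pi$ has image $\mathbb E^*$.

Let $g$ be the Kähler–Einstein metric of $B$. Take slopes with respect to $K_B$, normalized by $\mu(\Omega_B)=1$. The bundle $T_B$ is semistable. By the Bochner formula, holomorphic tensors with equally many upper and lower indices are parallel. Write $\mathcal U^{\ge t}$ for the Harder–Narasimhan subsheaf of $\mathcal U$ with slopes at least $t$, and similarly $\mathcal U^{>t}$.

We claim that
$$\mu_{\max}(T_M)\le0,\qquad \mu_{\min}(\mathcal V)>-1.\tag{2}$$
The bundle $\mathbb E$ is nef by Griffiths' curvature formula, so it suffices to show $\mathbb E^{\ge1}=0$. For reasons of slope, the Higgs field $\theta:\mathbb E\to\Omega_B\otimes\mathbb E^*$ maps $\mathbb E^{\ge1}$ into $\Omega_B\otimes(\mathbb E^*)^{\ge0}$. So $\mathbb E^{\ge1}\oplus(\mathbb E^*)^{\ge0}$ is a Higgs subsheaf of $\mathbb E\oplus\mathbb E^*$. The latter is semistable of degree zero [Si], which proves the claim.

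**Proposition 4.** Let $\mathfrak s$ be a semisimple quotient of $\mathfrak g$, and let $\mathfrak p\subset\mathfrak s$ be a parabolic subalgebra containing the image of $\mathfrak h$. Suppose that the kernel of the induced surjection $T_M\to\mathcal S/\mathcal P$ is vertical. Then $g$ is locally symmetric.

*Proof.* **Step 1. The position of $\Omega_B$ in $\mathcal S$.** By hypothesis, $df$ induces a surjection $\tau:\mathcal S\to\mathcal S/\mathcal P\to T_B$. Its transpose for the Killing form $\langle\,,\rangle$ is an embedding $\iota:\Omega_B\to\mathcal P^\perp$.

As in [AB, §10], slopes give
$$[\mathcal S^{\ge s},\mathcal S^{\ge t}]\subset\mathcal S^{\ge s+t},\qquad(\mathcal S^{\ge t})^\perp=\mathcal S^{>-t}.$$
So at general points $\mathcal Q=\mathcal S^{\ge0}$ is a parabolic subalgebra with nilradical $\mathcal S^{>0}$. We have
$$\iota(\Omega_B)=\mathcal P^\perp\cap\mathcal S^{\ge1}.\tag{3}$$
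The inclusion $\subset$ holds by slopes. Conversely, $\mathcal S^{\ge1}$ is orthogonal to the image of $\mathcal V$, by (2). An element of the right side therefore annihilates the vertical vectors, and so comes from $\Omega_B$.

By (3), $\iota(\Omega_B)$ is closed under the bracket. It is abelian, since $\operatorname{Hom}(\bigwedge^2\Omega_B,\Omega_B)=0$.

**Step 2. An endomorphism of $T_B$.** By slopes, $\tau(\mathcal Q)=0$. Hence
$$\rho:\mathcal Q\to\operatorname{End}T_B,\qquad\rho(s)v=-\tau(\nabla_vs),$$
is $\mathcal O_B$-linear. It vanishes on $\mathcal S^{>0}$, again by slopes.

In local coordinates $z$, put $e_z=\sum_i\nabla_{\partial/\partial z^i}\,\iota(dz^i)$. In other coordinates $w$,
$$e_w=e_z+\iota\big(d\log\det(\partial w/\partial z)\big).\tag{4}$$
So the $e_z$ define a global section of $\mathcal S/\mathcal Q$. This sheaf has negative slopes, so $e_z\in\mathcal Q$. Therefore $A=\rho(e_z)$ is a global holomorphic endomorphism of $T_B$, and it is parallel.

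Differentiating $\langle\iota(dz^i),s\rangle=0$ gives
$$\langle e_z,s\rangle=\operatorname{tr}\rho(s)\qquad(s\in\mathcal Q).\tag{5}$$

**Step 3. $A$ is invertible.** Pairs of parabolic subalgebras fall into finitely many conjugacy classes. Near a general point $x$ we can therefore trivialize the Lie algebra bundle $\mathcal S$ so that $\mathcal P=\mathfrak p$ and $\mathcal Q=\mathfrak q$ are constant. Write $\nabla_v=\partial_v+\operatorname{ad}a_v$. Since $\mathfrak p$ is its own normalizer, (1) gives $\tau(a_v)=v$. Also $\rho(s)v=\tau[s,a_v]$.

Let $\mathfrak b=\iota(\Omega_{B,x})$. By (3) it is stable under $\mathfrak p\cap\mathfrak q$. On $\mathfrak p\cap\mathfrak q$, then, $\rho$ is the natural representation on $\mathfrak s/\mathfrak b^\perp=\mathfrak b^*$. Since $\rho$ kills $\mathfrak q^\perp$, it is a representation of the parabolic subalgebra
$$\mathfrak q'=(\mathfrak p\cap\mathfrak q)+\mathfrak q^\perp.$$

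Choose a Cartan subalgebra $\mathfrak t\subset\mathfrak p\cap\mathfrak q$. Then $\mathfrak b$ is the sum of the root spaces for a set $\Delta$ of roots, and $\rho$ has weights $-\alpha$ for $\alpha\in\Delta$. As $\mathfrak b$ is abelian, a sum of two roots in $\Delta$ is neither a root nor zero. Hence $(\alpha,\beta)\ge0$ for all $\alpha,\beta\in\Delta$.

Let $t_\alpha\in\mathfrak t$ be dual to $\alpha$. The character $\operatorname{tr}\rho$ vanishes on the root spaces of $\mathfrak q'$ and equals $-\sum_\Delta\alpha$ on $\mathfrak t$. By (5), $e_z+\sum_\Delta t_\alpha$ is orthogonal to $\mathfrak q'$, so it lies in the nilradical of $\mathfrak q'$. By Lie's theorem, the eigenvalues of $A=\rho(e_z)$ are the numbers
$$\sum_{\alpha\in\Delta}(\alpha,\beta)>0\qquad(\beta\in\Delta).$$

**Step 4. The curvature is parallel.** Given $s\in\mathcal S_x$, choose a local holomorphic extension $\tilde s$ such that $\nabla\tilde s$ and the symmetric part of its derivative vanish at $x$. This determines the $2$-jet of $\tilde s$. Sending $s$ to the $2$-jet of the vector field $\tau(\tilde s)$ defines a holomorphic bundle map
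$$j:\mathcal S\to J^2T_B.$$
For $s\in\mathcal Q$, the jet $j(s)$ has value $0$ and linear part $\rho(s)$. So $C=j\circ\iota$ maps $\Omega_B$ to $S^2\Omega_B\otimes T_B$. This tensor has two upper and two lower indices, so it is parallel.

By (4), $e=e_z+\iota(\partial\log\det g)$ is a global smooth section of $\mathcal S$. The jet $j(e)$ has value $0$ and linear part $A$. Its covariant Hessian is a global smooth section $\Theta$ of $S^2\Omega_B\otimes T_B$. In coordinates, with Christoffel symbols $\mathsf G$,
$$\Theta(u,v)=(\text{holomorphic})+C(\partial\log\det g)(u,v)+\mathsf G(Au,v)+\mathsf G(u,Av)-A\,\mathsf G(u,v).$$

The curvature $R=\bar\partial\mathsf G$ is symmetric in $u,v$ and commutes with the parallel endomorphism $A$. Hence
$$\bar\partial\Theta=C(\bar\partial\partial\log\det g)+AR.$$
The first term on the right is parallel, by the Einstein equation. The second is $\bar\partial^*$-closed, by the Einstein equation and the Bianchi identity. A $\bar\partial$-exact form that is $\bar\partial^*$-closed vanishes. So $AR$ is parallel, and by Step 3 so is $R$. ∎

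The last step generalizes the use of Kähler–Einstein metrics in [KO1, KO2].

## 6. Proof of Theorem B

We verify the hypothesis of Proposition 4 in each case.

### The reductive case

Here $\mathfrak g_0=\mathfrak z\oplus\mathfrak s$, with $\mathfrak z$ central and $\mathfrak s$ semisimple. As a semisimple ideal of $\mathfrak g$, the algebra $\mathfrak s$ is also a quotient of $\mathfrak g$. Let $\tau_0=df\circ\pi:\mathcal A_0\to T_B$.

Since $\mathfrak z\cap\mathfrak h_0=0$, the degree zero bundle $\mathcal Z$ embeds in $T_M$. By (2) it is semistable, so $\tau_0(\mathcal Z)=0$. The transpose of $\tau_0$ is therefore a map $\iota:\Omega_B\to\mathcal S^{\ge1}$. Its values are nilpotent, and they lie in $\ker\pi$ by (2).

Put $\mathfrak l=\mathfrak h_0\cap\mathfrak s$. The algebra $\mathfrak l\cap\mathfrak l^\perp$ is solvable by Cartan's criterion, so its nilpotent elements form an $H$-invariant subalgebra $\mathfrak n$. We have just seen that $\iota(\Omega_B)\subset\mathcal N$.

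By Borel–Tits [BT], there is a parabolic subalgebra $\mathfrak p$ that contains the normalizer of $\mathfrak n$ and satisfies $\mathfrak n\subset\mathfrak p^\perp$. Then $\tau_0$ kills $\mathcal Z\oplus\mathcal P$, which is the required hypothesis.

### The other two cases

Let $\mathfrak s$ be the quotient of $\mathfrak g$ by its radical.

**Lemma 5.** There are a parabolic subalgebra $\mathfrak p\subset\mathfrak s$ containing the image of $\mathfrak h$, a representation $W$ of the adjoint group of $\mathfrak s$, and a line $\ell\subset W$ with stabilizer $\mathfrak p$, such that the associated line bundle $\mathcal L$ is ample on $B$.

*Proof.* The line $\ell_0=\bigwedge^n\mathfrak h^\perp\subset\bigwedge^n\mathfrak g^*$ gives the ample bundle $K_B\otimes\det\mathbb E$. Let $W_0$ be a simple quotient of the $\mathfrak g$-module generated by $\ell_0$, and put $r=\dim W_0$. Then $\ell_0$ injects into $W_0$, and the radical acts on $W_0$ by scalars. So
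$$\ell_1=\ell_0^{r}\otimes\det W_0^*\subset S^rW_0\otimes\det W_0^*$$
is an $H$-invariant line in a representation of the adjoint group. Its bundle is ample, because $c_1(\mathcal W_0)=0$.

An invariant homogeneous polynomial of positive degree that is nonzero on $\ell_1$ would trivialize a power of this bundle. Hence $\ell_1$ is unstable. Kempf's optimal parabolic subgroup $P$ contains the stabilizer of $\ell_1$ [Ke].

By [RR, Proposition 1.12], the leading term of $\ell_1$ is semistable for the Levi factor, after twisting by a character dual to the optimal cocharacter. So on the stabilizer of $\ell_1$, a positive power of the character of $\ell_1$ agrees with a strictly dominant character of $P$. Take for $W$ the module with this highest weight, and for $\ell$ its highest weight line. ∎

By (1), the kernel of $T_M\to\mathcal S/\mathcal P$ consists of the directions in which $\nabla$ preserves $\mathcal L$.

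**Case (c).** Here $M=B$, and we use Bott's vanishing argument. Up to a constant, $c_1(\mathcal L)\in H^1(\Omega_B)$ is the contraction of the second fundamental form of $\mathcal L\subset\mathcal W$ with its extension class. So it comes from $H^1((\mathcal S/\mathcal P)^*)$. Since $c_1(\mathcal L)^n\ne0$, the bundle $\mathcal S/\mathcal P$ has rank $n$, and the kernel is zero.

**Case (a).** We use the following consequence of Corlette's theorem [Co].

(∗∗) *A semisimple flat bundle on a compact Kähler manifold has a Hermitian metric for which $\log|w|$ is plurisubharmonic for every local flat section $w$.*

Indeed, the harmonic metric is a pluriharmonic map to the space of Hermitian forms $h$, on which $h\mapsto\log h(w,w)$ is geodesically convex.

Now $\mathcal W$ is flat, and $V$ acts on it by commuting parallel endomorphisms. After a finite cover of $B$, the monodromy fixes the finitely many weights of this action. Choose a composition series of $W$ for the joint action of $\pi_1(B)$ and $V$. Each factor is an irreducible local system on which $V$ acts by scalars.

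The smallest term of the series containing $\mathcal L$ gives a nonzero map $u:\mathcal L\to\overline{\mathcal W}$ to one such factor. Where $u\ne0$, it locally defines a holomorphic map $\delta$ to $\mathbb P(\overline W)$.

We claim that $\delta$ is generically an immersion. Give $\mathcal L$ a positively curved metric and $\overline{\mathcal W}$ the metric of (∗∗). Let $x$ be a maximum point of $|u|$. If the claim fails, the fibre of $\delta$ through $x$ contains a curve germ. Along its normalization we can choose a frame $s$ of $\mathcal L$ with $u(s)$ flat. Then
$$\log|u|=\log|u(s)|-\log|s|$$
is subharmonic and nonconstant there, contradicting the maximum principle.

Suppose that $v+\pi(a)$ lies in the kernel, with $v\in T_B$ and $a\in V$. By (1), $\nabla_vs+a\cdot s\in\mathcal L$ for a local frame $s$ of $\mathcal L$. Since $a$ is scalar on $\overline W$, we get $d\delta(v)=0$. So $v=0$ at general points. The kernel is a subbundle, hence it is vertical everywhere.

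### Conclusion

In all three cases $g$ is locally symmetric with negative Ricci curvature, so $\widetilde B$ is a bounded symmetric domain $D$. The universal cover of the torus family is an affine bundle over the contractible Stein manifold $D$. It is therefore $\mathbb C^k\times D$. By Grauert's Oka principle, the flag bundle over it is trivial. ∎

## 7. Proof of Theorem C

**Lemma 6.** If $B$ is a compact quotient of a bounded symmetric domain $D$, then every finite-dimensional $\pi_1(B)$-invariant Lie algebra of holomorphic vector fields on $D$ is semisimple.

*Proof.* Otherwise it contains a nonzero irreducible local system $I$ of commuting fields. Let $r$ be their generic rank. Evaluation gives a nonzero section $t$ of $\bigwedge^rI^*\otimes\bigwedge^rT_B$. Measure it using (∗∗) and $g$, and let $x$ be a maximum point.

The local orbit $O$ through $x$ has dimension $r$. By commutativity, a field in $I$ that vanishes at $x$ vanishes on $O$. So $t|_O=w\otimes(v_1\wedge\dots\wedge v_r)$ with $w$ flat.

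The domain $D$ has nonpositive bisectional curvature and negative holomorphic sectional curvature. By the Gauss equation, $O$ has negative Ricci curvature. Thus $\log|v_1\wedge\dots\wedge v_r|$ is strictly plurisubharmonic on $O$. So is $\log|t|$, which is a contradiction. ∎

**Necessity.** Suppose that the geometry is flat. Let $\mathfrak a\subset\mathfrak{gl}(V)$ be the derived algebra of the Lie algebra of the Zariski closure of $\Gamma$. By semisimplicity and the theorem of the fixed part [De, Si], $\mathfrak a$ is a real subvariation of Hodge structure of $\operatorname{End}V$ and contains the values of the Higgs field. So the period map $p$ takes values in a single orbit $D'$ of the corresponding real group. This orbit is a totally geodesic complex submanifold of Siegel space.

Let $\overline V$ be the image of $V$ in $\mathfrak k\cong\mathfrak g$. Since $H$ is connected, the monodromy of $\mathfrak k$ consists of inner automorphisms. By Chevalley's theorem on algebraic hulls, the derived algebra of the Lie algebra of its Zariski closure lies in $\operatorname{ad}\mathfrak g$. Hence every element of $\mathfrak a$ acts on $\overline V$ as $\operatorname{ad}y$ for some Killing field $y$.

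Any such $y$ normalizes $\overline V$, so it preserves the fibration and projects to $D$. These projections form a $\pi_1(B)$-invariant Lie algebra $\mathfrak m$. Since $p(x)$ is the space of translations vanishing over $x$, the map $p$ intertwines $\mathfrak m$ with the action of $\mathfrak a$. Thus $p:D\to D'$ is a submersion, and $\mathfrak m$ maps onto the algebra $\mathfrak a'$ of vector fields that $\mathfrak a$ induces on $D'$.

By Lemma 6, the kernel of $\mathfrak m\to\mathfrak a'$ has a unique complementary ideal. This ideal is equivariantly isomorphic to $\mathfrak a'$. Its fields therefore descend to the covering $\hat B\to B$ with group $\Gamma$.

Since $\Gamma$ is discrete, $\hat B\to D'$ is a proper submersion, and the flows of these fields make it a holomorphic fibre bundle. The fibre has ample canonical bundle, hence finite automorphism group. So the bundle is trivial. By uniqueness of complete Kähler–Einstein metrics, $p$ is the projection onto a factor of a metric product. It is therefore totally geodesic.

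**Sufficiency.** Given a Kuga family, averaging a Kähler form as in §4 gives (∗). The universal cover is thus the total space of $V/p(x)$ over $D$, and deck transformations have the form
$$(x,v)\mapsto(\gamma x,\lambda v+c),\qquad \lambda\in GL(V),\ c\in V.$$

A holomorphic totally geodesic map is equivariant for a homomorphism of Lie algebras, and extends equivariantly to the compact duals [Sa, Ch. II]. Let $\check p:\check D\to\operatorname{Gr}(k,V)$ be this extension, and let $X$ be the total space of $V/\check p$. The complex Lie group
$$\{(\gamma,\lambda)\in\operatorname{Aut}\check D\times GL(V):\check p\circ\gamma=\lambda\circ\check p\}\ltimes V$$
acts transitively on $X$ and contains the deck transformations. The universal cover is open in $X$, so we obtain a flat geometry. ∎

## 8. Proofs of the corollaries

*Proof of Corollary D.* The cocycle $c$ of §4 shows that $\Lambda$ injects into $\pi_1(M')=\pi_1(M)$. Hence $k=0$. By Theorem B(c), $M'=B$ has contractible universal cover and finite fundamental group, so it is a point. ∎

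*Proof of Corollary E.* A conformal structure in dimension $n\ge3$ determines a parabolic geometry modelled on the quadric. If $M$ contains a rational curve, it is the quadric with its standard structure [BM2].

Otherwise apply Theorem A and suppose that $b,k>0$. Work along the section, as in §5, and let $q:S^2T_M\to N$ be the conformal structure, with $N$ a line bundle.

For $u\in\mathbb E_x$, the translation field $u$ vanishes over $x$. Up to sign, its linear part is the nilpotent endomorphism $\theta_u(v)=\theta(df(v))u$ of $T_M$. It is conformal and traceless, so it is skew for $q$.

Trivialize $N_x$. Restricting $q(w,\cdot)$ to the vertical space $\mathbb E_x^*$ defines a surjection $r:T_{M,x}\to\mathbb E_x$. The tensor
$$q(\theta_{r(w)}v,w')=\langle\theta(df(v))\,r(w),\,r(w')\rangle$$
is skew in $v,w'$. It is symmetric in $w,w'$, by the symmetry of the Higgs field. A tensor with these two symmetries is zero. So $\theta=0$ and $\mathbb E$ is unitary flat.

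Comparing maximal destabilizing subsheaves under $T_M\cong\Omega_M\otimes N$ now gives $\mathbb E^*\cong\Omega_B\otimes N$. Hence $k=b$ and $2b\,c_2(B)=(b-1)c_1(B)^2$. Since $n\ge3$, we have $b\ge2$. This contradicts Yau's inequality
$$2(b+1)\,c_2(B)\cdot K_B^{b-2}\ge b\,K_B^b.$$

So either $b=0$ and $M$ is a torus quotient, or $k=0$ and $K_M$ is ample. In the second case $M$ is a quotient of the Lie ball, by [KO2]. In both cases $q\otimes q^{-1}$ is parallel. On a torus this makes the structure constant. On the Lie ball it makes it the standard structure, whose null cone is the only nondegenerate quadric cone preserved by the holonomy. Both structures are flat. ∎
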